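\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem~\ref{thm:parafree}}
\newtheorem*{thmB}{Theorem~\ref{thm:milnor}}
\newtheorem*{thmC}{Theorem~\ref{thm:slice}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Milnor Invariants, Slice Disks and Kleinian Groups}
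\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every string link has the same Milnor invariants as exactly one string link in a homology ball whose group is residually nilpotent. We also determine which sequences of Milnor invariants occur. This extends Artin's classification of pure braids. Similarly, if a slice knot has Alexander polynomial of degree $2g\geq 4$, then a slice disk singles out one $3$-manifold bounded by each capped-off genus $g$ Seifert surface, together with some tori. This manifold is a canonical substitute for a derivative of the knot. Both results come from a theorem that constructs a geometrically finite Kleinian group from a Lagrangian subspace of the $L^{(2)}$-cohomology of a surface.
\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ is \textbf{slice} if it bounds a locally flat disk in $B^4$. A \textbf{string link} is a collection of disjoint arcs in $D^2\times[0,1]$, the $i^{th}$ of which joins $(p_i,0)$ to $(p_i,1)$. We also allow the ambient space to be a homology ball with the same boundary. The study of knots and string links up to concordance rests on one consequence of duality: when a surface bounds, half of its homology dies. For a slice knot this yields a metabolizer of the Seifert form, and Cochran, Orr and Teichner found such a half-dimensional subspace at every stage of the derived series \cite{COT}. For a string link, Milnor's invariants record what dies at every stage of the lower central series.

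One would like to turn these algebraic data back into geometry. Cochran, Harvey and Leidy represented a metabolizer by a link on the Seifert surface, called a \emph{derivative} of the knot, and used it to define second-order signatures \cite{CHL}. The main difficulty is that such a representative is far from unique. Moreover, a slice knot need not have a slice derivative on a given surface \cite{CD}, and it is not known whether it has one on some surface \cite{PP}. Likewise, the Milnor invariants up to any fixed length are shared by a great many unrelated string links \cite{HL}.

\medskip
\textbf{Question}: Do the data at all stages, taken together, single out a geometric object?
\medskip

When the relevant group is free the answer is classical.

\begin{thm}[see {\cite{Ja}}]\label{thm:jaco}
If $\Sigma$ is a closed oriented surface of genus $g$, then every epimorphism from $\pi_1(\Sigma)$ to a free group of rank $g$ is induced by a unique handlebody bounded by $\Sigma$.
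\end{thm}

Artin's description of pure braids as automorphisms of a free group \cite{Ar} is a result of the same kind, and so is the theorem of Casson and Gordon on fibered ribbon knots \cite{CG}. A handlebody is found by locating simple closed curves in the kernel of the homomorphism. In concordance theory, however, the target is seldom free, and there may be no kernel at all (Example~\ref{ex:baumslag}). We show that a canonical $3$-manifold exists nonetheless.

A group is \textbf{parafree of rank $\boldsymbol g$} if it is residually nilpotent and has the same lower central quotients as the free group of rank $g$. A \textbf{homology handlebody} is a compact oriented $3$-manifold with the integral homology of a handlebody.

\begin{thmA}
Let $G$ be a finitely generated parafree group of rank $g\geq2$, let $\Sigma$ have genus $g$, and let $\varphi:\pi_1(\Sigma)\to G$ be surjective on $H_1$. Then $\Sigma$ bounds a unique homology handlebody $V$ such that $\varphi$ extends to an injection $\pi_1(V)\to G$.
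\end{thmA}

Let $\widehat F$ be the nilpotent completion of the free group $F$ on $x_1,\dots,x_m$. The longitudes of an $m$-component string link are elements $\lambda_1,\dots,\lambda_m\in\widehat F$, and knowing them is the same as knowing all of its Milnor invariants. They form a \textbf{special} $m$-tuple: $\prod\lambda_ix_i\lambda_i^{-1}=\prod x_i$, and $x_i$ has exponent sum zero in $\lambda_i$. Artin's theorem says that pure braids correspond bijectively to special $m$-tuples in $F$.

\begin{thmB}
Let $m\geq2$. A special $m$-tuple in $\widehat F$ is realized by a string link in a homology ball if and only if it lies in a finitely generated group $G$ such that $F\subset G\subset\widehat F$ and $H_1(F)\to H_1(G)$ is onto. In that case it is realized by exactly one string link in a homology ball whose group is residually nilpotent.
\end{thmB}

Thus each string link $L$ has a canonical model $L_0$ that depends only on its Milnor invariants. \emph{Every} invariant of $L_0$, such as its volume or its Floer homology, is a topological concordance invariant of $L$. Furthermore, for string links with residually nilpotent groups, concordance is the same as isotopy, and both the finite type invariants and the solvable filtration are complete (Corollary~\ref{cor:complete}).

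For slice knots we prove the following. Here $\pi_r^{(\omega)}$ is the intersection of the rational derived series.

\begin{thmC}
Let $K$ be a slice knot with a Seifert surface of genus $g\geq 2$, and suppose $\deg\Delta_K(t)=2g$. Let $\Sigma$ be the capped-off surface, and let $\pi$ be the group of a slice disk. Then there is a unique compact, oriented, irreducible, atoroidal $3$-manifold $V$, bounded by $\Sigma$ and possibly some tori, such that $\pi_1(\Sigma)\to\pi^{(1)}/\pi_r^{(\omega)}$ extends to an injection of $\pi_1(V)$.
\end{thmC}

The hypothesis on the degree holds, for instance, for minimal genus surfaces of alternating knots. When $V$ is a handlebody, its meridians form a derivative of maximal Alexander nullity (Corollary~\ref{cor:derivative}). It was asked in \cite[Section 5]{CHL} whether such a derivative always exists. We do not settle that question when $V$ is not a handlebody, nor do we give a criterion for a knot to be slice.

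The closest earlier results concern realization alone. Habegger and Lin realized the special tuples in each nilpotent quotient of $F$ \cite{HL}. Levine \cite{Le} and Sakasai \cite{Sa} realized data that satisfy the boundary relation in an algebraic closure of $F$, which is a priori stronger than satisfying it in $\widehat F$. These constructions use surgery and give no preferred representative. Kleinian groups have been recognized by conformal methods under an assumption of word hyperbolicity, by Ha\"issinsky \cite{Ha} and in a recent preprint on Cannon's conjecture \cite{OA}. Our groups are not assumed to be hyperbolic, to be finitely presented, or to satisfy Poincar\'e duality.

All three theorems follow from Theorem~\ref{thm:main}. We consider functions of finite energy on the disconnected $G$-cover of $\Sigma$. The condition that half of the homology dies is exactly what is needed to solve the $\bar\partial$-equation within this class. The dipole construction of Hilbert, Courant and Weyl then embeds a family of components of the cover in the Riemann sphere (Section~\ref{sec:spheres}). The planarity of each single component is in the spirit of Maskit's theorem \cite{Ma}. The stabilizer of the family is a Kleinian group. In Section~\ref{sec:finite} we use integrality properties of $L^{(2)}$-invariants to prove that it is geometrically finite.

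\section{Notation and Background}\label{sec:notation}

Throughout, $\Sigma$ is a closed connected oriented surface of genus $g\geq2$. Uniqueness of a manifold bounded by $\Sigma$ means uniqueness up to a homeomorphism that is the identity on $\Sigma$. A $3$-manifold is \textbf{atoroidal} if each $\Z^2$ in its fundamental group is conjugate into a boundary torus.

The \textbf{rational derived series} is given by $\pi_r^{(0)}=\pi$ and $\pi_r^{(n+1)}=\ker(\pi_r^{(n)}\to H_1(\pi_r^{(n)};\Q))$. Each $\pi/\pi_r^{(n)}$ is poly-torsion-free-abelian (\textbf{PTFA}). A residually PTFA group is locally indicable and residually amenable.

For a countable group $G$ let $\N G\subset\U G$ be its von Neumann algebra and its algebra of affiliated operators. We write $\dim_G$, $\tr_G$ and $\rk_G$ for the von Neumann dimension, trace and rank \cite{Lu}. We use the following results.

\begin{itemize}
\item[(F1)] If $G$ is locally indicable, the division closure $\D=\D_G$ of $\Q G$ in $\U G$ is a skew field. The number $\rk_G$ is the rank over $\D$, and so is an integer \cite[Theorem 1.1]{JL}. If $G$ is PTFA then $\D$ is the Ore quotient field.
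\item[(F2)] Let $N_i$ and $N$ be normal subgroups of a finitely generated free group $E$, with $E/N$ locally indicable. Suppose that each element of $N$ lies in almost all $N_i$, and each other element in only finitely many. Then $\rk_{E/N_i}A\to\rk_{E/N}A$ for every matrix $A$ over $\Z E$ \cite[Theorem 1.5]{JL}.
\item[(F3)] If $G$ is residually amenable, a square matrix of full rank over $\Z G$ has Fuglede--Kadison determinant at least $1$ \cite[Theorem 13.3]{Lu}. If the diagonal blocks of a block triangular operator are injective with dense image, its determinant is the product of theirs \cite[Theorem 3.14]{Lu}.
\item[(F4)] (Waldhausen) Let $h:(V,\partial V)\to(V',\partial V')$ be a degree one map of compact oriented irreducible $3$-manifolds with nonempty boundary, which are not solid tori. If $h$ is injective on $\pi_1(V)$ and on the group of each boundary component, then $h$ is homotopic to a homeomorphism. The homotopy can be fixed on any boundary component on which $h$ is already a homeomorphism \cite[Theorem 13.6]{He}.
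\end{itemize}

Let $G$ be countable and residually PTFA, and let $\varphi:\pi_1(\Sigma)\to G$ be nontrivial. Then $H^1(\Sigma;\D)$ has dimension $2g-2$. The cup product and the pairing $(x,y)\mapsto\bar xy$ on coefficients give it a nonsingular $\D$-valued form.

\begin{defn}
The map $\varphi$ is \textbf{Lagrangian} if the image of $H^1(G;\D)\to H^1(\Sigma;\D)$ has dimension $g-1$ and the cup product form vanishes on it.
\end{defn}

Give $\Sigma$ a complex structure and a smooth triangulation. Embed it in a countable simplicial $K(G,1)$-complex $B$, so that the inclusion induces $\varphi$. A tilde denotes the $G$-cover, and we put $\Omega=\wt\Sigma$. The components of $\Omega$ correspond to the cosets of $Q=\varphi(\pi_1(\Sigma))$.

A \textbf{Dirichlet function} is a function $u:\wt B\to\R$ that is Lipschitz on each closed simplex $\sigma$ and satisfies
$$
\sum_{\gamma\in G}\operatorname{Lip}(u|\gamma\sigma)^2<\infty\qquad\text{for each }\sigma .
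$$
Its values at the vertices have a simplicial coboundary $\delta u$. The next lemma uses a standard device (compare \cite{PT}).

\begin{lem}\label{lem:Y}
Every finite subcomplex $Y_0\subset B$ lies in a finite subcomplex $Y$ with the following properties. The spaces $H^1(Y;\D)$ and $H^1(G;\D)$ have the same image in $H^1(Y_0;\D)$. The restrictions to $\wt Y_0$ of the $\ell^2$-cocycles on $\wt Y$ have the same closure as the restrictions of the $\delta u$, for $u$ a Dirichlet function.
\end{lem}

\begin{proof}
As $Y$ grows, the images of the finite-dimensional spaces $Z^1(Y;\D)$ in $Z^1(Y_0;\D)$ stabilize to the image of $Z^1(B;\D)$. Choose $Y$ in the stable range. A cocycle $b\in Z^1(B;\D)$ has countably many values in $\U G$. Hence there are projections $e\in\N G$, with trace arbitrarily close to $1$, such that all the values of $be$ are bounded. Applying $be$ to a vector of $\ell^2(G)$ gives a cocycle on $\wt B$ that is square summable on each orbit of edges. Since $\wt B$ is contractible, this cocycle is $\delta u$ for a piecewise linear Dirichlet function $u$. The two closures are therefore nested and have the same dimension.
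\end{proof}

\section{Dirichlet Functions and Spheres}\label{sec:spheres}

In this section and the next, $\varphi$ is Lagrangian. Let $\A$ be the space of restrictions to $\Omega$ of Dirichlet functions. It contains the constants and $C_c^\infty(\Omega)$. Let $Z$ be the closure of $d\A$ in the space of real $L^2$ one-forms on $\Omega$.

Let $\overline\A$ consist of the $L^2_{loc}$-limits $u$ of sequences $u_k\in\A$ with $du_k\to du$ in $L^2$. The one nonlinear fact we need is this: if $u_1,\dots,u_n\in\overline\A$ and $\chi:\R^n\to\R$ is smooth with bounded derivative, then $\chi(u_1,\dots,u_n)\in\overline\A$. This is clear for $\A$, and it passes to limits by dominated convergence. In particular, products of bounded elements of $\overline\A$ lie in $\overline\A$.

\begin{lem}\label{lem:Z}
The orthogonal complement of $Z$ is $*Z$. In particular
\begin{equation}\label{eq:iso}
\int_\Omega du\wedge dv=0\qquad\text{for all }u,v\in\overline\A,
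\end{equation}
and $\alpha\mapsto\sqrt2\,\alpha^{0,1}$ is an isometry from $Z_{\mathbb C}$ onto the space of $L^2$ forms of type $(0,1)$.
\end{lem}

\begin{proof}
The $L^2$ one-forms decompose as $\overline{dC_c^\infty}\oplus*\overline{dC_c^\infty}\oplus\mathcal H$, where $\mathcal H$ is the space of harmonic forms and $\dim_G\mathcal H=2g-2$. Apply Lemma~\ref{lem:Y} with $Y_0=\Sigma$, together with the $L^2$ de Rham theorem. We find that $Z=\overline{dC_c^\infty}\oplus\mathcal H_0$, where $\dim_G\mathcal H_0=g-1$ and the wedge pairing vanishes on $\mathcal H_0$. So $\mathcal H_0\perp*\mathcal H_0$, and $\mathcal H=\mathcal H_0\oplus*\mathcal H_0$ by a count of dimensions. The last assertion follows because $(*\alpha)^{0,1}=i\alpha^{0,1}$.
\end{proof}

We say that a space of forms or cochains \textbf{splits along} a union $E$ of components of $\Omega$ if it is preserved by multiplication by the indicator function of $E$.

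\begin{prop}\label{prop:spheres}
There is a partition of $\Omega$ into unions of components, called \textbf{spheres}. For each sphere $S$ there is a holomorphic embedding $f_S:S\to\Ch$ whose image has full measure, and the following hold.
\begin{itemize}
\item[1)] $G$ permutes the spheres, and acts by M\"obius transformations in the coordinates $f_S$.
\item[2)] $Z$ is the Hilbert sum of the spaces $Z_S=\{f_S^*dv:v\in W^{1,2}(\Ch)\}$. It splits along $E$ if and only if $E$ is a union of spheres.
\item[3)] If $u\in\A$ then $u\circ f_S^{-1}\in W^{1,2}(\Ch)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $p\in\Omega$ and a coordinate $z$ centered at $p$. Let $\theta$ be $1/z$ times a cutoff function supported near $p$. By Lemma~\ref{lem:Z} there is a unique $\alpha\in Z_{\mathbb C}$ with $\alpha^{0,1}=\bar\partial\theta$ away from $p$. Then
$$
\eta_p=d\theta-\alpha
$$
is closed and of type $(1,0)$, hence meromorphic. It is independent of the cutoff, and a change of coordinate only multiplies it by a constant. Let $S_p$ be the union of the components on which $\eta_p\not\equiv0$.

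Choose $u_k\in\A_{\mathbb C}$ with $du_k\to\alpha$ and with mean zero on a disk around $p$. By the Poincar\'e inequality and a diagonal argument we may assume that, on each component, one of two things happens. Either $u_k$ converges almost everywhere and in $L^2_{loc}$ to a primitive $u$ of $\alpha$, or $|u_k|\to\infty$ almost everywhere. In the second case put $u=\infty$. Then $f=\theta-u$ is a holomorphic map $\Omega\to\Ch$.

If $\chi\in C^\infty(\Ch)$, then $\chi(-u_k)$ converges to $\chi(-u)$, and the differentials converge in $L^2$. Since $\chi(f)-\chi(-u)\in C_c^\infty(\Omega)$, we obtain
\begin{equation}\label{eq:chif}
\chi\circ f\in\overline\A\qquad\text{for all }\chi\in C^\infty(\Ch).
\end{equation}

Let $S$ be the union of the components on which $f$ is not constant. Let $n(w)$ be the number of preimages of $w$ in $S$. By \eqref{eq:iso} and \eqref{eq:chif},
$$
\int_{\Ch}n\,d\chi_1\wedge d\chi_2=0\qquad\text{for all }\chi_1,\chi_2\in C^\infty(\Ch).
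$$
So $n$ is almost everywhere constant. A small disk around $p$ covers a neighborhood of $\infty$ once, while the image of the rest of $S$ has finite Euclidean area. Hence $n=1$ almost everywhere. Since $f|S$ is open, it is an embedding, and its image has full measure.

Let $q\in S-\{p\}$. Write $1/(w-f(q))$ as the sum of a smooth function on $\Ch$ and a function supported in a small disk around $f(q)$. By \eqref{eq:chif} and the uniqueness of $\eta_q$, we see that $\eta_q$ vanishes off $S$ and equals $d(1/(f-f(q)))$ on $S$, when it is computed in the coordinate $f-f(q)$. The same argument, applied to the function $w$, treats $q=p$. Thus $S_q=S$ for all $q\in S$. The sets $S_p$ therefore partition $\Omega$. They are the spheres, and we put $f_S=f|S$.

We have also shown that the bidifferential
$$
\frac{df(q)\,df(r)}{(f(q)-f(r))^2}
$$
on $S\times S$ is determined by $Z$. Suppose that another embedding $f'$ of $S$ has the same bidifferential. Integrating in $r$ shows that, after composition with a M\"obius transformation, $f'$ agrees with $f$ on one component. Let $q$ vary in that component and let $r\in S$ be arbitrary. Comparing poles in the variable $f(q)$ gives $f'(r)=f(r)$. Since $G$ preserves $Z$ and the complex structure, this proves 1).

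By \eqref{eq:chif} we have $Z_S\subset Z$. The $(0,1)$-parts of the forms in $(Z_S)_{\mathbb C}$ give all the $L^2$ forms of type $(0,1)$ on $S$, since $\bar\partial$ is onto on $\Ch$. By Lemma~\ref{lem:Z} the $Z_S$ span $Z$. If $Z$ splits along $E$ and $p\in E$, then $1_E\eta_p=\eta_p$ by uniqueness, so $S_p\subset E$. This proves 2).

If $u\in\A$ is bounded, apply \eqref{eq:iso} to $u\cdot\chi_1(f)$ and $\chi_2(f)$. The resulting identity says that $(f_S^{-1})^*du$ is the distributional derivative of $u\circ f_S^{-1}$ on all of $\Ch$. For general $u$, apply this to $k\tanh(u/k)$ and let $k\to\infty$. This proves 3).
\end{proof}

Let $\Omega^0$ be the component of $\Omega$ that corresponds to the coset $Q$. Let $S_0$ be the sphere containing it, put $f=f_{S_0}$, and let $G_0\supset Q$ be the stabilizer of $S_0$. The group $G_0$ acts by M\"obius transformations, freely and properly discontinuously, on the dense open set $f(S_0)$. The quotient is the closed surface $\Sigma$. Hence $G_0$ is a torsion-free Kleinian group, its domain of discontinuity is exactly $f(S_0)$, and its limit set has measure zero.

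\section{The Stabilizer of a Sphere is Geometrically Finite}\label{sec:finite}

\begin{thm}\label{thm:main}
Let $G$ be a countable residually PTFA group, and let $\varphi:\pi_1(\Sigma)\to G$ be Lagrangian. Then there is a unique compact, oriented, irreducible, atoroidal $3$-manifold $V$, bounded by $\Sigma$ and possibly some tori, such that $\varphi$ extends to an injection $\pi_1(V)\to G$.
\end{thm}

The group of $V$ will be $G_0$. Nothing in Section~\ref{sec:spheres} prevents $G_0$ from being infinitely generated, or from having a degenerate end. We exclude the first by the integrality of ranks and the second by the determinant inequality.

\subsection{Finite generation}

\begin{lem}\label{lem:fg}
The group $G_0$ is finitely generated.
\end{lem}

\begin{proof}
Lift the $m$ edges of $\Sigma$ to $\Omega^0$. This identifies the $\ell^2$ one-cochains on $\Omega$ with $\ell^2(G)^m$. Let $L\subset\ell^2(G)^m$ be the closure of $\delta\A$. It consists of the cocycles whose piecewise linear interpolations lie in $Z$, so it splits along the same sets as $Z$. Let $P\in M_m(\N G)$ be the projection onto $L$. If $H\supset Q$ is a subgroup, then $L$ splits along $H\Omega^0$ if and only if the entries of $P$ lie in $\N H$. By Proposition~\ref{prop:spheres}, this happens if and only if $H\supset G_0$.

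For such a subgroup $H$, consider the locally indicable group $E_H=\Z[G/H]\rtimes G$. Let $s\in E_H$ be the basis element given by the coset $H$. For $\gamma\in G$ we have $s\gamma s^{-1}=\gamma$ if $\gamma\in H$, and $s\gamma s^{-1}\notin G$ otherwise. So the entries of $P$ lie in $\N H$ if and only if $sPs^{-1}=P$ over $\N E_H$.

By Lemma~\ref{lem:Y}, $L$ is the closure of $A_1(\ker A_2)$ for some matrices $A_1,A_2$ over $\Z G$. Therefore the closed span of the images of $P$ and $sPs^{-1}$ has dimension
$$
d(H)=\rk_{E_H}\begin{pmatrix}A_2&0\\0&sA_2s^{-1}\\A_1&sA_1s^{-1}\end{pmatrix}-2\rk_GA_2 .
$$
We have shown that $d(H)=\dim_GL$ if and only if $H\supset G_0$.

Write $G_0$ as an increasing union of finitely generated groups $H_i\supset Q$. Then $E_{G_0}$ is the direct limit of the $E_{H_i}$. By (F2), $d(H_i)\to d(G_0)$. By (F1) these numbers are integers. Thus $d(H_i)=\dim_GL$ for large $i$, and then $H_i=G_0$.
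\end{proof}

\subsection{Harmonic functions in a degenerate end}

Let $N=\HH/G_0$, and suppose that $N$ is not geometrically finite. By the tameness theorem \cite{Ag,CaG} and Canary's theorem \cite{Can}, $N$ has a simply degenerate end. So there is a sequence of simplicial hyperbolic surfaces of one finite topological type that leave every compact set and are $\pi_1$-injective in the complement of a compact core.

Each of these surfaces has a point carrying two noncommuting loops of uniformly bounded length. A null-homotopic loop of bounded length in $N$ contracts within a bounded distance. Hence, far out in the end, the two loops do not commute in $G_0$ either. We obtain a number $r\geq3$, points $x_i\in\HH$, and elements $a_i,b_i\in G_0$ such that:
\begin{itemize}
\item the images of the $x_i$ lie in the convex core and leave every compact set;
\item $a_i$ and $b_i$ move $x_i$ by at most $r-1$, and generate a nonelementary group.
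\end{itemize}
By the Margulis lemma, the injectivity radius at the $x_i$ is bounded below. In what follows $C$ denotes various constants that do not depend on $i$.

Given $\alpha\in Z$, write $\alpha|S_0=f^*dv$, and let $h$ be the harmonic extension of $v$ to $\HH$. For $y\in\HH$, the components of $dh(y)$ in an orthonormal frame have the form $\langle\alpha,\zeta_{y,j}\rangle$, $j=1,2,3$. By conformal invariance, the vectors $\zeta_{y,j}\in Z_{S_0}$ all have the same norm. The quadratic form
$$
\mathcal E_i(\alpha)=\sum_{\gamma\in G}\int_{B(x_i,r)}\sum_j\langle\alpha,\gamma\zeta_{y,j}\rangle^2\,dy
$$
defines a positive equivariant operator $T_i$ on $Z$, which may be unbounded. For every bounded equivariant operator $A$,
\begin{equation}\label{eq:trace}
\tr_G(T_iA)=\int_{B(x_i,r)}\sum_j\langle A\zeta_{y,j},\zeta_{y,j}\rangle\,dy .
\end{equation}
In particular $\tr_GT_i\leq C$.

\begin{lem}\label{lem:small}
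For each $\epsilon>0$, the dimension of the spectral subspace of $T_i$ for the interval $(\epsilon,\infty)$ tends to $0$.
\end{lem}

\begin{proof}
Put $U_i=G_0\cdot B(x_i,r)$. We first claim that the total time that Brownian motion spends in $U_i$ tends to infinity in probability, uniformly over starting points in $U_i$.

Let $N_1$ be the closed $1$-neighborhood of the convex core. Its boundary is compact. Since the limit set has measure zero, Brownian motion started in $N_1$ almost surely reaches $\partial N_1$. Consider harmonic functions on a compact exhaustion of $N_1$ that equal $0$ on $\partial N_1$ and $1$ on the outer boundary. They tend to $0$, and so do their energies, which are their fluxes through $\partial N_1$.

Let $q_i$ be the probability of reaching $\partial N_1$ before the unit ball around $x_i$. Comparison with the functions just described shows that the energy of $q_i$ tends to $0$. The lift of $q_i$ to $B(x_i,r+1)$ is nonnegative and subharmonic, and vanishes on $B(x_i,1)$. The Poincar\'e and mean value inequalities give $q_i\to0$ uniformly on $U_i$. Each time a path reaches $G_0\cdot B(x_i,1)$, it stays in $U_i$ at least until it has moved distance $1$. These durations are independent and identically distributed, and the number of them tends to infinity in probability. This proves the claim.

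Now fix $y\in B(x_i,r)$ and $\alpha\in Z$. Let $\xi$ be the Killing field of a unit speed translation along a geodesic through $y$. The function $\xi h$ is the harmonic extension of $\xi v$. The $L^2$ norm of $\xi v$, for the visual measure from $y$, is at most $C\|\alpha\|$. So $\xi h$ gives an $L^2$-bounded martingale along Brownian paths from $y$.

Stop a path when it has spent time $s$ in $U_i$. If this never happens, use the limiting value of the martingale. Apply the optional stopping theorem, square, and average over $s\in[0,\tau]$. With $\mathcal G$ the Green function of $\HH$, this gives
$$
(\xi h)(y)^2\leq\frac2\tau\int_{U_i}\mathcal G(y,z)(\xi h)(z)^2\,dz+C\|\alpha\|^2\,\mathrm{Prob}(\text{time in }U_i\leq\tau).
$$
The unit ball around $y$ contributes at most $C\|\alpha\|^2$ to the integral. Outside that ball $\mathcal G(y,z)\leq Ce^{-2d(y,z)}$ and $|\xi(z)|\leq e^{d(y,z)}$, so the rest contributes at most $C\mathcal E_i(\alpha)$. Letting $\tau$ grow slowly with $i$, we obtain numbers $\epsilon_i\to0$ such that
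$$
\langle\alpha,\zeta_{y,j}\rangle^2\leq\epsilon_i\big(\mathcal E_i(\alpha)+\|\alpha\|^2\big)\qquad\text{for all }\alpha\in Z,\ y\in B(x_i,r).
$$
Equivalently, $\langle(1+T_i)^{-1}\zeta_{y,j},\zeta_{y,j}\rangle\leq\epsilon_i$. By \eqref{eq:trace}, $\tr_G\big(T_i(1+T_i)^{-1}\big)\to0$, and the lemma follows.
\end{proof}

\subsection{The determinant}

\begin{lem}\label{lem:gf}
The group $G_0$ is geometrically finite.
\end{lem}

\begin{proof}
Suppose not, and keep the notation above. By Lemma~\ref{lem:fg} we may enlarge $B$ so that it contains a finite connected subcomplex $Y_0\supset\Sigma$ whose group has image $G_0$. Each component of $\wt Y_0$ contains exactly one sphere. Choose $Y$ as in Lemma~\ref{lem:Y}. Let $\cZ\subset\ell^2(G)^m$ be the space of $\ell^2$-cocycles on $\wt Y$, where $m$ is now the number of edges of $Y$.

A cocycle $z\in\cZ$ has a piecewise linear primitive $u$ on $\wt Y_0$, and $z\mapsto\alpha_z=du|\Omega$ is a bounded map $\cZ\to Z$. By Lemma~\ref{lem:Y} and Proposition~\ref{prop:spheres}, the restriction of $u$ to each sphere $\gamma S_0$ is of class $W^{1,2}(\Ch)$. It therefore has a harmonic extension $h$ to the corresponding copy $\gamma\HH$ of hyperbolic space.

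Fix a vertex $p\in\Omega^0$. Define $A_i:\cZ\to\ell^2(G)^2$ and $\partial_i:\ell^2(G)\to\ell^2(G)^2$ by
\begin{align*}
(A_iz)(\gamma)&=\big(u(\gamma a_ip)-u(\gamma p),\ u(\gamma b_ip)-u(\gamma p)\big),\\
(\partial_ik)(\gamma)&=\big(k(\gamma a_i)-k(\gamma),\ k(\gamma b_i)-k(\gamma)\big).
\end{align*}
Both are given by matrices over $\Z G$. Since $\langle a_i,b_i\rangle$ is not amenable, $\partial_i$ is injective with closed image. The orthogonal complement of this image has dimension $1$. Let $R_i$ be $A_i$ followed by the projection onto that complement.

\emph{Step 1: $R_i$ is small.} Put $k_z(\gamma)=u(\gamma p)-h(\gamma x_i)$. Then $k_z(\gamma)=\langle z,\gamma\kappa\rangle$ for some vector $\kappa\in\cZ$. So $k_z$ tends to zero at infinity, and $z\mapsto k_z$ is an affiliated operator. In particular, the $z$ with $k_z\in\ell^2(G)$ are dense in every closed invariant subspace of $\cZ$.

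The values of $A_iz-\partial_ik_z$ are the differences $h(\gamma a_ix_i)-h(\gamma x_i)$ and $h(\gamma b_ix_i)-h(\gamma x_i)$. Interior estimates for harmonic functions therefore give
$$
\|R_iz\|^2\leq C\,\mathcal E_i(\alpha_z)\qquad\text{whenever }k_z\in\ell^2(G).
$$
Apply this on the subspace of those $z$ for which $\alpha_z$ lies in the spectral subspace of $T_i$ for $[0,\epsilon]$. We see that the spectral subspace of $R_i^*R_i$ for $(C\epsilon,\infty)$ has dimension at most that of $T_i$ for $(\epsilon,\infty)$. Thus $\tr_G(R_i^*R_i)\leq C$, and Lemma~\ref{lem:small} holds with $R_i^*R_i$ in place of $T_i$.

\emph{Step 2: $R_i$ is not zero.} Suppose that $R_i=0$, and let $u$ be a piecewise linear Dirichlet function. Then $u(\gamma p)$ tends to a constant as $\gamma\to\infty$ in $\langle a_i,b_i\rangle$. Hence so does $h(\gamma x_i)$.

Let $\Lambda$ be the limit set of a rank two Schottky subgroup of $\langle a_i,b_i\rangle$. It has positive logarithmic capacity and consists of conical limit points. Outside a set of capacity zero, the nontangential limits of $h$ exist and give the quasicontinuous representative of $v=u\circ f^{-1}$. So $v$ is constant quasi-everywhere on $\Lambda$. This is also true of the compactly supported Lipschitz functions on $f(S_0)$. By Proposition~\ref{prop:spheres}, these two kinds of function together span a dense subspace of $W^{1,2}(\Ch)$. But the functions that are constant quasi-everywhere on $\Lambda$ form a proper closed subspace. This contradiction shows that $R_i\neq0$.

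\emph{Step 3: $R_i$ cannot be small.} From the integral equations that define $\cZ$, choose a maximal subset that is independent over $\D$. Complete it to a basis with coordinate functionals. Omitting one of these functionals at a time gives finitely many $(m-1)\times m$ matrices $D_j$ over $\Z G$. Their kernels $\cZ_j$ have dimension $1$ and span a dense subspace of $\cZ$.

By Step 2 we may pass to a subsequence and fix $j$ so that $R_i|\cZ_j\neq0$ for all $i$. Consider the square matrix
$$
M_i=\begin{pmatrix}D_j&0\\A_i&\partial_i\end{pmatrix}
$$
of size $m+1$ over $\Z G$. It is block triangular with respect to the decomposition $\cZ_j^\perp\oplus\cZ_j\oplus\ell^2(G)$ of its domain. The diagonal blocks are $D_j|\cZ_j^\perp$, $R_i|\cZ_j$ and $\partial_i$. Its rank exceeds $m$, so by (F1) the rank is $m+1$. Thus $R_i|\cZ_j$ is injective with dense image. The norms of the other two blocks are bounded, so (F3) gives
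$$
1\leq\det M_i\leq C\det(R_i|\cZ_j).
$$

On the other hand, let $\mu_i$ be the spectral measure of $(R_i|\cZ_j)^*(R_i|\cZ_j)$. It is a probability measure. By Step 1 its mean is bounded, and $\mu_i([0,\epsilon])\to1$ for every $\epsilon>0$. Hence $2\log\det(R_i|\cZ_j)=\int\log\lambda\,d\mu_i\to-\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Kleinian manifold $(\HH\cup f(S_0))/G_0$ is geometrically finite. Its conformal boundary $\Sigma$ is closed, so all of its cusps have rank two. Removing open cusp neighborhoods leaves a manifold $V$ with the required properties.

Let $V'$ be another such manifold, and let $H\subset G$ be the image of its group. The boundary tori of $V'$ are incompressible, hence $\D$-acyclic. So the image of $H^1(H;\D)$ in $H^1(\Sigma;\D)$ is isotropic. It contains the image of $H^1(G;\D)$, and so the two are equal. It follows that $Z$ splits along $H\Omega^0$, and hence $G_0\subset H$.

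Since $V'$ is aspherical, this inclusion is induced by a map $V\to V'$ that is the identity on $\Sigma$. Since $V'$ is atoroidal, we may arrange that it takes boundary tori to boundary tori. It then has degree one, and (F4) completes the proof.
\end{proof}

\section{Parafree Groups}\label{sec:parafree}

\begin{thm}\label{thm:parafree}
Let $G$ be a finitely generated parafree group of rank $g\geq2$, let $\Sigma$ have genus $g$, and let $\varphi:\pi_1(\Sigma)\to G$ be surjective on $H_1$. Then $\Sigma$ bounds a unique homology handlebody $V$ such that $\varphi$ extends to an injection $\pi_1(V)\to G$.
\end{thm}

Such a group $G$ is residually torsion-free nilpotent. So it is residually PTFA, and it is residually a finite $p$-group for every prime $p$. For a matrix $A$ over $\Z G$, let $\rk_pA$ be the rank of its augmentation modulo $p$. The group ring of a finite $p$-group over $\F_p$ is local, so (F2) gives
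\begin{equation}\label{eq:rank}
\rk_GA\geq\rk_pA .
\end{equation}

Call a finite connected $2$-complex $Y\supset\Sigma$, equipped with a simplicial map to $B$, \textbf{adapted} if $\pi_1(Y)\to G$ is onto and $H_1(Y)\cong H_1(G)$. Every finite $2$-complex over $B$ lies in an adapted one. The dimension count in the next lemma follows Bridson and Reid \cite{BR}.

\begin{lem}\label{lem:paralag}
If $Y$ is adapted then $\dim H^1(Y;\D)=g-1$. Moreover $\varphi$ is Lagrangian.
\end{lem}

\begin{proof}
The pro-$p$ completion of $\pi_1(Y)$ has $g$ generators and maps onto that of $G$, which is free of rank $g$. So the two completions agree. If $Y_P$ is the cover given by a finite $p$-quotient $P$ of $G$, it follows that $b_1(Y_P)=(g-1)|P|+1$. Now (F2) gives the first assertion. Since $H_1(Y,\Sigma;\F_p)=0$, \eqref{eq:rank} gives $H^1(Y,\Sigma;\D)=0$. So $H^1(Y;\D)$ injects into $H^1(\Sigma;\D)$.

The pro-$p$ completion of $\pi_1(Y_P)$ is also free. Hence the cup product of two classes in $H^1(Y_P;\Z)$ vanishes modulo every power of $p$, and so it evaluates to zero on the preimage of $\Sigma$. On one-cochains, the cup product form is given by a matrix $A$ over $\Z G$. Its restriction to the kernel of the coboundary matrix $\delta$ has rank
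$$
\rk\begin{pmatrix}A&\delta^*\\\delta&0\end{pmatrix}-2\rk\delta .
$$
This vanishes for each $P$, and therefore for $G$ by (F2). Since $Y$ may be taken arbitrarily large, Lemma~\ref{lem:Y} shows that $\varphi$ is Lagrangian.
\end{proof}

Let $V$ be given by Theorem~\ref{thm:main}. Commuting elements of a complete free Lie algebra over $\Q$ are proportional, so $G$ contains no $\Z^2$. Thus $\partial V=\Sigma$. To compute the homology of $V$ we extend its cohomology classes over $B$, using the level sets of Dirichlet maps to the plane. Fix an adapted complex $Y$ that contains the $2$-skeleton of $V$.

\begin{lem}\label{lem:arcs}
For every arc in $V$ with its ends on $\Sigma$ there is a cocycle $c\in Z^2(B;\Z G)$ with two properties. Its pullback to $Y$ is a coboundary over $\D$. Its augmentation $\bar c$ pulls back to the Poincar\'e dual of the arc in $H^2(V;\Z)$.
\end{lem}

\begin{proof}
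Let $\Phi:\wt B\to\R^2$ be a pair of Dirichlet functions. For $y\in\R^2$ and an oriented $2$-simplex $\sigma$, put $c_y(\sigma)=\deg(\Phi|\sigma,y)$. By the area formula,
$$
\sum_{\gamma\in G}\int|c_y(\gamma\sigma)|\,dy\leq C\sum_{\gamma\in G}\operatorname{Lip}(\Phi|\gamma\sigma)^2<\infty .
$$
So for almost every $y$ the cochain $c_y$ has finite support on each orbit. It is then a cocycle with coefficients in $\Z G$.

Given $\chi\in C_c^\infty(\R^2)$, choose a bounded one-form $\omega$ with $d\omega=\chi\,dy_1\wedge dy_2$. Then $\int\chi(y)c_y\,dy$ is the coboundary of the cochain $e\mapsto\int_e\Phi^*\omega$, which is square summable on $\wt Y$. Hence, for each $\ell^2$-cycle $z$ on $\wt Y$, we have $c_y(z)=0$ for almost every $y$. Using a countable dense set of cycles, we see that almost every $c_y$ annihilates all of them. So almost every $c_y$ is a coboundary over $\D$ on $Y$.

Lift the arc so that its ends lie in components $\Omega^1$ and $\Omega^2$ of $S_0$. Since $\pi_1(V)$ injects into $G$, we have $H_1(V;\Z G)=0$. Therefore the map
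$$
H^2(V;\Z G)\cong H_1(V,\Sigma;\Z G)\to H_0(\Sigma;\Z G)\cong H^2(\Sigma;\Z G)
$$
is injective. It records the total value of a cocycle on each component of $\Omega$. If $\Omega^1=\Omega^2$ we may take $c=0$. Otherwise it suffices to find $\Phi$, and a set of $y$ of positive measure, for which these totals are $\pm1$ on $\Omega^1$, $\mp1$ on $\Omega^2$, and $0$ on all other components.

Choose points $w_j\in f(\Omega^j)$. Let $\Psi:\Ch\to\R^2$ be the orthogonal projection of the round sphere along the chord from $w_1$ to $w_2$. The point $y_0=\Psi(w_1)$ is a regular value, and its two preimages $w_1,w_2$ have opposite signs. By Proposition~\ref{prop:spheres} there are Dirichlet maps $\Phi_k$ such that $\Phi_k\circ f^{-1}\to\Psi$ in $W^{1,2}(\Ch)$, while the energy of $\Phi_k$ on $\Omega-S_0$ tends to $0$.

After passing to a subsequence, the convergence holds almost everywhere, and it is uniform on the boundaries of two small disks $\Delta_j\subset\Omega^j$ around the points $f^{-1}(w_j)$. Let $U$ be a sufficiently small disk around $y_0$. For large $k$ and $y\in U$, the degrees of $\Phi_k$ on $\Delta_1$ and $\Delta_2$ are $\pm1$ and $\mp1$. Moreover
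$$
\int_{\Omega-\Delta_1-\Delta_2}1_U(\Phi_k)\,|\det d\Phi_k|\to0 .
$$
So for large $k$, a set of $y\in U$ of positive measure has no other preimages in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parafree}]
Suppose that $Y$ has $v$ vertices and $e$ edges, and let $\delta$ be its coboundary matrix on one-cochains. Since $H_1(Y)\cong\Z^g$, Lemma~\ref{lem:paralag} gives
$$
\rk_G\delta=e-v-(g-1)=\rk_p\delta\qquad\text{for every prime }p.
$$
Append to $\delta$ a cocycle $c$ from Lemma~\ref{lem:arcs}. This does not change $\rk_G$. By \eqref{eq:rank} it does not change $\rk_p$ either. So $\bar c$ is a coboundary modulo $p$ on $Y$, and hence on $V$.

The classes $\bar c$ generate $H^2(V;\Z)$. This finitely generated group is therefore divisible by every prime, and so it is zero. Thus $H_2(V)=0$ and $H_1(V)$ is free abelian, so $V$ is a homology handlebody.

Let $V'$ be any homology handlebody as in the theorem. A closed summand of $V'$ would have a perfect, residually nilpotent group. By the Poincar\'e conjecture, $V'$ is irreducible. It is atoroidal because $G$ contains no $\Z^2$. So $V'=V$ by Theorem~\ref{thm:main}.
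\end{proof}

\begin{ex}\label{ex:baumslag}
Thicken a pair of pants. To its three boundary annuli attach solid tori, so that the annuli wind $2$, $2$ and $3$ times around the cores. The result is a homology handlebody of genus two with group $\langle a,b,c\mid a^2b^2c^3\rangle$. This group is parafree \cite{BC} and freely indecomposable. So the boundary is incompressible and $\varphi$ is injective. Theorem~\ref{thm:parafree} recovers the manifold although $\varphi$ has no kernel.
\end{ex}

\section{Milnor Invariants of String Links}\label{sec:milnor}

String links in homology balls are considered up to homeomorphisms that fix the boundary. In $D^2\times[0,1]$ this is the same as isotopy. With the zero framing, the boundary of the exterior of an $m$-component string link is a fixed surface $\Sigma$ of genus $m$, with
$$
\pi_1(\Sigma)=\big\langle x_1,\dots,x_m,l_1,\dots,l_m\ \big|\ \textstyle\prod l_ix_il_i^{-1}=\prod x_i\big\rangle .
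$$
If $\pi$ is the group of the string link, then $F\to\pi$ induces isomorphisms on all lower central quotients, by Stallings' theorem \cite{St}. This gives a map $\pi\to\widehat F$, which is injective exactly when $\pi$ is residually nilpotent. The longitudes $\lambda_i$ are the images of the $l_i$, and the Milnor invariants are their Magnus coefficients.

\begin{thm}\label{thm:milnor}
Let $m\geq2$. A special $m$-tuple in $\widehat F$ is realized by a string link in a homology ball if and only if it lies in a finitely generated group $G$ such that $F\subset G\subset\widehat F$ and $H_1(F)\to H_1(G)$ is onto. In that case it is realized by exactly one string link in a homology ball whose group is residually nilpotent.
\end{thm}

\begin{proof}
If the tuple comes from a string link, take $G$ to be the image of its group in $\widehat F$.

Conversely, suppose that $G$ is given. The map $F/\gamma_kF\to G/\gamma_kG$ of lower central quotients is onto, and the projection $\widehat F\to F/\gamma_kF$ gives it a left inverse. So $G$ is parafree of rank $m$. Since the tuple is special, the assignments $x_i\mapsto x_i$ and $l_i\mapsto\lambda_i$ define a map $\varphi:\pi_1(\Sigma)\to G$. Let $V$ be the homology handlebody of Theorem~\ref{thm:parafree}.

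The surjection $H_1(V)\to H_1(G)\cong\Z^m$ is an isomorphism, so the $x_i$ form a basis of $H_1(V)$. Attaching $2$-handles along the meridians produces a homology ball. The cocores form a string link with exterior $V$, and the curves $l_i$ give its zero framing because of the condition on exponent sums. Its group embeds in $\widehat F$, and its longitudes are the $\lambda_i$.

Finally, suppose that $V_1$ and $V_2$ are exteriors of string links with residually nilpotent groups and the same longitudes. Both groups embed in $\widehat F$, and the embeddings agree on $\pi_1(\Sigma)$. Together they generate a finitely generated group $G'$ whose first homology is generated by the $x_i$. As above, $G'$ is parafree of rank $m$. The uniqueness in Theorem~\ref{thm:parafree}, applied to $G'$, gives $V_1=V_2$.
\end{proof}

\begin{cor}\label{cor:complete}
Let $L$ and $L'$ be string links in $D^2\times[0,1]$ with $m\geq2$ components and residually nilpotent groups. The following are equivalent.
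\begin{itemize}
\item[1)] $L$ and $L'$ are isotopic.
\item[2)] $L$ and $L'$ are topologically concordant.
\item[3)] $L^{-1}L'$ is $(n)$-solvable for every $n$.
\item[4)] $L$ and $L'$ have the same finite type invariants.
\item[5)] $L$ and $L'$ have the same Milnor invariants.
\end{itemize}
\end{cor}

\begin{proof}
Condition 1) implies all the others. Conditions 2), 3) and 4) each imply 5), by \cite{St}, \cite{Ot} and \cite{BN} respectively. Theorem~\ref{thm:milnor} shows that 5) implies 1).
\end{proof}

\textbf{Open Problem}: If $L$ lies in $D^2\times[0,1]$, must its residually nilpotent model $L_0$ also lie in $D^2\times[0,1]$?

\section{Derivatives of Slice Knots}\label{sec:slice}

Let $M_K$ be the zero surgery on a slice knot $K$. Let $W$ be the exterior of a slice disk, so that $\partial W=M_K$, and put $\pi=\pi_1(W)$. A Seifert surface caps off to a closed surface $\Sigma\subset M_K$. A \textbf{derivative} is a link on the Seifert surface whose components form a basis for a metabolizer of the Seifert form. A $g$-component derivative $J$ has \textbf{maximal Alexander nullity} if the first homology of the universal abelian cover of its zero surgery $M_J$ has rank $g-1$ over $\Z[\Z^g]$.

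\begin{thm}\label{thm:slice}
Let $K$ be a slice knot with a Seifert surface of genus $g\geq 2$, and suppose $\deg\Delta_K(t)=2g$. Let $\Sigma$ be the capped-off surface, and let $\pi$ be the group of a slice disk. Then there is a unique compact, oriented, irreducible, atoroidal $3$-manifold $V$, bounded by $\Sigma$ and possibly some tori, such that $\pi_1(\Sigma)\to\pi^{(1)}/\pi_r^{(\omega)}$ extends to an injection of $\pi_1(V)$.
\end{thm}

\begin{proof}
Put $G=\pi^{(1)}/\pi_r^{(\omega)}$. By Theorem~\ref{thm:main} it suffices to show that $\pi_1(\Sigma)\to G$ is Lagrangian. By transversality, $\Sigma$ bounds a $3$-manifold $V'\subset W$ that lifts to the infinite cyclic cover $W_\infty$. So the image of $H^1(G;\D)$ is isotropic. We must show that its dimension is at least $g-1$.

For $n\geq1$ put $G_n=\pi^{(1)}/\pi_r^{(n+1)}$ and $\D_n=\D_{G_n}$. The hypothesis on the degree says that $M_K$ cut along $\Sigma$ is a rational homology product. So $H_1(\Sigma;\Q)$ is the rational Alexander module of $K$. Half of this module survives in $W_\infty$, and hence $\pi_1(\Sigma)\to G_n$ is nontrivial.

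A finite pair that is acyclic over $\Q$ is also acyclic over the quotient field of any PTFA coefficient system \cite[Proposition 2.10]{COT}. Therefore
$$
H_1(\Sigma;\D_n)\cong H_1(M_K;\D_n[t^{\pm1}]),
$$
and this space has dimension $2g-2$. Its kernel in $H_1(W;\D_n[t^{\pm1}])=H_1(W_\infty;\D_n)$ is its own annihilator under a nonsingular linking form \cite[Theorems 2.13 and 4.4]{COT}. So the kernel has dimension $g-1$.

Since $\pi_r^{(\omega)}\subset\pi_r^{(n+2)}$, we have $H_1(W_\infty;\D_n)\cong H_1(G;\D_n)$. Thus, for every finite complex $Y$ with $\Sigma\subset Y\subset B$, the map $H_1(\Sigma;\D_n)\to H_1(Y;\D_n)$ has rank at least $g-1$. By (F2) the same holds over $\D$. Lemma~\ref{lem:Y} completes the proof.
\end{proof}

\begin{cor}\label{cor:derivative}
In Theorem~\ref{thm:slice}, $V$ is a handlebody if and only if some derivative $J$ has all of its components in $\pi_r^{(\omega)}$. Such a $J$ is unique up to handle slides on $\Sigma$. It has maximal Alexander nullity, and its zero-th order signature vanishes. If $V$ is not a handlebody, then $\pi/\pi_r^{(\omega)}$ contains the group of a closed oriented surface of positive genus.
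\end{cor}

\begin{proof}
If $J$ exists, its components are null-homotopic in $V$. By Dehn's lemma and irreducibility, $V$ is a handlebody with meridians $J$. This also gives the uniqueness. If $V$ is not a handlebody, then compressing its boundary as far as possible leaves a closed incompressible surface. This gives the last assertion.

Suppose that $V$ is a handlebody, and let $J$ be a system of meridians lying on the Seifert surface. Over both $\Q$ and $\D_1$, the kernels of $H_1(\Sigma)\to H_1(V')$ and $H_1(\Sigma)\to H_1(W_\infty)$ are nested and half-dimensional, so they agree. Hence the components of $J$ bound chains in $V'$ over both fields. Their push-offs bound chains in a disjoint parallel copy of $V'$. Over $\Q$, this shows that $J$ is a derivative.

Both $W$ and $M_K$ are acyclic over the quotient field $\mathcal K$ of $\pi/\pi_r^{(2)}$. So the chains over $\D_1$ show that the $\mathcal K$-valued linking matrix of $J$ in $M_K$ is zero. This matrix presents the first homology over $\mathcal K$ of the result of surgery on $J$, which is $M_J\#S^1\times S^2$ \cite[Section 8.1]{CHL}. Therefore $H_1(M_J;\mathcal K)$ has dimension $g-1$.

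By \cite[Propositions 5.6 and 8.1]{CHL}, the coefficient system on $M_J$ is the abelianization followed by an injection. So $J$ has maximal Alexander nullity. Finally, \cite[Corollary 5.9]{CHL} bounds the absolute value of the zero-th order signature by $g-1$ minus the nullity, and this bound is now zero.
\end{proof}

The proof of Theorem~\ref{thm:slice} uses only that $W$ is a homology circle. In that generality, manifolds other than handlebodies do occur.

\begin{ex}
Let $V$ be any homology handlebody of genus $g\geq2$ with residually nilpotent group. Choose a handlebody $H\subset\operatorname{int}V$ whose inclusion is a homology equivalence. Choose an orientation-preserving homeomorphism of $H$ that acts on $H_1(H)$ with characteristic polynomial $t^g-t+1$. Form $W$ by gluing $V\times[0,1]$ to its mapping torus along $H\times[0,1]$.

Then $W$ is a homology circle. It is the exterior of a slice disk in a homology ball, for a knot in a homology sphere that has $\partial V$ as a capped-off Seifert surface. The map $V\to W_\infty$ is a homology equivalence. By Stallings' theorem, $\pi_1(V)$ injects into $\pi^{(1)}/\pi_r^{(\omega)}$. So $V$ is the manifold that this slice disk singles out.
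\end{ex}

\textbf{Open Problem}: Is there a version of Theorem~\ref{thm:slice} for Seifert surfaces with $\deg\Delta_K(t)<2g$?

\end{document}
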